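# Symplectic representatives of homology classes of positive volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $a\in H^2(X;\mathbb R)$ and $z\in H_{2n}(X;\mathbb Z)$ satisfy $\langle a^n,z\rangle>0$. We show that a multiple of $z$, depending only on $n$, is represented by a closed symplectic manifold whose symplectic class is the pullback of $a$. This proves Lê's conjecture on symplectic submanifolds in all degrees below the middle dimension. For $n=2$ no multiple is needed and the fundamental group can be prescribed. As a consequence we determine the fundamental groups of closed symplectically aspherical manifolds.

## 1. Introduction

Homology has integer coefficients, and symplectic manifolds are oriented by their forms.

If $z\in H_{2n}(Y)$ is represented by a closed symplectic submanifold of $(Y,\omega)$, then $\langle[\omega]^n,z\rangle>0$. Lê [Le, Conjecture 1] conjectured that, for closed $Y$, every class satisfying this inequality has a positive multiple represented by a symplectic submanifold. Behind the conjecture lies a symplectic version of Steenrod's realization problem:

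> Given a space $X$ and $a\in H^2(X;\mathbb R)$, which homology classes have a positive multiple of the form $f_*[M]$, with $(M,\omega)$ closed symplectic and $[\omega]=f^*a$?

### Previous results

- Donaldson [Do] represented multiples of the Poincaré duals of powers of an integral class $[\omega]$. Auroux [Au] extended this to top Chern classes of vector bundles twisted by a high power of the prequantum line bundle.
- Lê [Le] deduced that every even-dimensional class has a multiple which is a *difference* of two symplectic submanifolds.
- For surfaces in manifolds of dimension at least six, the conjecture was proved by Lê [Le] and, with no multiple, by Li [Li]. Hamilton [Ha] showed that it fails for surfaces in four-manifolds.
- Fine and Panov [FP] showed that every closed oriented even-dimensional manifold receives a map of positive degree from a symplectic manifold. Their theorem prescribes neither the degree nor the symplectic class.

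To my knowledge, the realization problem was open for every $n\ge2$, as was the conjecture for every $n\geq 2$ in codimension at least four.

### New results

Let $\pi_i^s$ be the stable homotopy groups of spheres. Put
$$e_1=e_2=1,\qquad e_j=\prod_{i=1}^{2j-1}|\pi_i^s|\quad(j\ge3),\qquad d_n=e_1\cdots e_n .$$
In particular $d_1=d_2=1$.

**Theorem A.** *Let $X$ be a connected CW complex and $n\ge1$. Let $a\in H^2(X;\mathbb R)$ and $z\in H_{2n}(X)$ satisfy $\langle a^n,z\rangle>0$. Then there are a closed connected symplectic $2n$-manifold $(M,\omega)$ and a map $f:M\to X$ with*
$$f_*[M]=d_nz,\qquad[\omega]=f^*a .$$
*The manifold $M$ can be taken to be an aspherical iterated surface bundle.*

Positivity is necessary, so this solves the realization problem in all dimensions.

**Theorem B.** *Let $(Y,\omega_Y)$ be a connected symplectic manifold, and let $z\in H_{2n}(Y)$ satisfy $\langle[\omega_Y]^n,z\rangle>0$, with $n\geq 1$. If $4n<\dim Y$, then $d_nz$ is represented by a closed connected embedded symplectic submanifold. If $4n=\dim Y$, it is represented by an immersed one.*

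**Theorem C.** *In the setting of Theorem A, suppose that $n=2$ and $\pi_1X$ is finitely presented. Then there are a closed connected symplectic four-manifold $(M,\omega)$ and a map $f:M\to X$ inducing an isomorphism on $\pi_1$, with $f_*[M]=z$ and $[\omega]=f^*a$.*

Recall that a symplectic form is *aspherical* if it vanishes on $\pi_2$.

**Corollary D.**

1. *Every closed connected oriented $2n$-manifold receives a map of degree $d_n$ from a symplectic aspherical iterated surface bundle. In dimension four the degree is one.*
2. *A finitely presented group $\Gamma$ is the fundamental group of a closed symplectically aspherical manifold of dimension at least four if and only if some $a\in H^2(\Gamma;\mathbb R)$ has $a^2\ne0$.*

Part 1 strengthens [FP]. Part 2 answers [KRT2, Question 6.1], since dimension two contributes only surface groups. The abelian case was settled in [KRT1].

Theorem B does not cover every case of Lê's conjecture. The conjecture is false in codimension two (Section 6). I leave open the embedded problem for $\tfrac12\dim Y\le 2n\le\dim Y-4$.

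### Method

The starting point is the approach of Ibáñez, Kędra, Rudyak and Tralle [IKRT]. They express symplectic asphericity by saying that $[\omega]$ is pulled back from a target space, $K(\pi,1)$. They then arrange that standard constructions, in particular Thurston's construction on bundles [Th], preserve this property. We do the same for an arbitrary target and a prescribed class.

First we represent $z$ by an iterated surface bundle, using the Galatius–Randal-Williams form of the Madsen–Weiss theorem. Thurston's construction would spoil the class $f^*a$ by adding a large class from the base. The main step shows that this addition can be cancelled, in families, by adding handles to the base surface.

Related uses of handles and commutators appear in Kotschick–Morita [KM], Entov [En] and Lalonde–Teleman [LT]. We need only the classical fact that a function of mean zero is a sum of Poisson brackets. For Theorem C we also kill loops by vanishing cycles, as in [ABKP, KRT1], and by Luttinger surgery, as in [FPS].

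## 2. Towers of surface bundles

A *marked surface bundle* is a bundle $q:S\to B$ of closed connected oriented surfaces of positive genus, together with a fibrewise orientation-preserving embedding $B\times D\subset S$, where $D$ is a disc. Write $q^!:H_i(B)\to H_{i+2}(S)$ for its Gysin map.

A *tower* is a sequence of smooth marked surface bundles
$$M=M_n\to M_{n-1}\to\dots\to M_1\to M_0=\mathrm{pt}.$$
Its total space is aspherical. Let $F_j$ be the fibre of $M\to M_{n-j}$. Thus $\dim F_j=2j$ and $F_n=M$.

In this section $X$ is a finite connected complex with base point $x_0$, and $z_j\in H_{2j}(X)$ are arbitrary classes for $1\le j\le n$.

**Lemma 1.** *There are a finite connected complex $K$, a marked surface bundle $q:S\to K$, a map $w:S\to X$ with $w(K\times D)=x_0$, and classes $y_j\in H_{2j}(K)$, such that:*

- *the restriction of $w$ to a fibre is onto on $\pi_1$ and represents $z_1$;*
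- *$w_*q^!y_j=e_{j+1}z_{j+1}$ for $1\le j<n$.*

*Proof.* Let $\theta:BSO(2)\times X\to BO(2)$ be the obvious map. Let $MT\theta$ be the Thom spectrum of the negative of the tautological plane bundle. For $i>0$, the homology suspension, the Thom isomorphism and projection give a map
$$\kappa:H_i(\Omega^\infty MT\theta)\to H_i(MT\theta)\cong H_{i+2}(BSO(2)\times X)\to H_{i+2}(X).$$
It is invariant under translations of the loop space $\Omega^\infty MT\theta$. An oriented surface bundle $q:S\to K$ with a map $w:S\to X$ has a Pontryagin–Thom map $t:K\to\Omega^\infty MT\theta$. The Pontryagin–Thom description of the Gysin map gives
$$\kappa\, t_*=w_*q^!. \tag{1}$$

Let $\mathcal N$ classify bundles of compact connected oriented surfaces with trivialized boundary $S^1$, equipped with a map to $X$ that sends the boundary to $x_0$ and is onto on $\pi_1$ on each fibre. Capping with a disc gives a bundle of closed surfaces, and hence a Pontryagin–Thom map. Gluing on a two-holed torus mapped to $x_0$ gives a map $\mathcal N\to\mathcal N$.

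We use [GRW, Theorem 1.5] in dimension two. It says that the Pontryagin–Thom maps (see [GMTW]), suitably translated, induce an integral homology isomorphism
$$\operatorname{hocolim}(\mathcal N\to\mathcal N\to\cdots)\longrightarrow\Omega^\infty MT\theta. \tag{2}$$
That theorem allows arbitrary $\theta$ with connected domain, so there is no further condition on $\pi_1X$.

*Claim. For $j\ge2$, the image under $\kappa$ of the spherical classes in degree $2j-2$ contains $e_jH_{2j}(X)$.*

Restriction to $\mathrm{pt}\times X$ gives a map $\Sigma^{-2}\Sigma^\infty X_+\to MT\theta$. So the image contains that of the stable Hurewicz map $\pi^s_{2j}(X_+)\to H_{2j}(X)$. In the Atiyah–Hirzebruch spectral sequence, the differentials leaving $H_{2j}(X)$ land in groups annihilated by $|\pi^s_1|,\dots,|\pi^s_{2j-1}|$ respectively. This proves the claim for $j\ge3$.

For $j=2$, represent a given class by a closed connected oriented four-manifold $W\to X$. After connected sums with $\pm\mathbb{CP}^2$, assume that $W$ has signature zero. An integral lift $x$ of $w_2(W)$ then has $x^2\equiv0\pmod 8$. Take a connected sum with $S^2\times S^2$ and add to $x$ a class $(2,2l)$, of square $8l$, to arrange that $x^2=0$.

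Let $L$ be the oriented plane bundle with Euler class $x$. The stable bundle $TW-L$ has $w_2=0$, so it is trivial on the 3-skeleton and is pulled back from $S^4$. It also has $p_1=0$, so it is trivial. By the Pontryagin–Thom construction, a stable isomorphism $TW\cong L\oplus\mathbb R^2$ defines an element of $\pi_2MT\theta$ that maps to the given class. This proves the claim.

Now represent $z_1$ by a connected surface of positive genus. Add tori that map through circles to make the map onto on $\pi_1$. Removing a disc gives a point of $\mathcal N$. By the claim, translation invariance and (2), the component of this point in the homotopy colimit carries classes $y_j$ that $\kappa$ sends to $e_{j+1}z_{j+1}$. These finitely many classes come from a finite connected complex $K$ mapping to the component of some finite stabilization of our surface. Take the induced bundle, cap it off, and apply (1). ∎

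**Proposition 2.** *There are a tower $M$ and a map $f:M\to X$ with $f_*[F_j]=d_jz_j$ for all $j$. Moreover, $f|F_1$ is onto on $\pi_1$, and $f(M_{n-1}\times D)=x_0$.*

*Proof.* For $n=1$, take a fibre in Lemma 1. For $n>1$, apply induction to $K$ and $y_1,\dots,y_{n-1}$ to obtain a tower $M_{n-1}$ with a map to $K$. Let $M$ be the pullback of $S$, with a smooth bundle structure, and let $f$ be induced by $w$. Then $f_*[F_1]=z_1$. Naturality of the Gysin map gives
$$f_*[F_{j+1}]=w_*q^!(d_jy_j)=d_{j+1}z_{j+1}.\qquad∎$$

## 3. Thurston's construction in a prescribed class

We use the following standard fact.

**(P)** On a smooth bundle with closed fibres, a smooth family of exact forms on the fibres has a smooth family of primitives. Every smooth family of forms on the fibres is the restriction of a form on the total space.

The first statement follows from fibrewise Hodge theory, and the second from a choice of connection.

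### Curvature

Let $p:E\to\Sigma$ be a bundle over an oriented surface, with closed connected fibre $F$ of dimension $2k\ge2$. We omit $p^*$ from the notation. Let $\alpha$ be a closed 2-form on $E$ that is nondegenerate on the fibres. Orient $E$ using $\alpha^k$ and the orientation of $\Sigma$.

The $\alpha$-orthogonal complement of the fibres is a horizontal distribution. Let $R(\alpha)$ be the restriction of $\alpha$ to it, regarded as a section of $p^*\Lambda^2T^*\Sigma$. Then
$$\alpha^{k+1}=(k+1)\,\alpha^k\wedge R(\alpha).$$
So $\alpha$ is symplectic with the correct orientation exactly when $R(\alpha)>0$. For a 2-form $\rho$ on $\Sigma$, we have $R(\alpha+\rho)=R(\alpha)+\rho$.

For $u\in C^\infty(E)$, let $\nabla u$ be the horizontal part of $du$. Define the Poisson bracket on each fibre by
$$\{u,v\}\,\alpha^k=k\,du\wedge dv\wedge\alpha^{k-1}.$$
The quantities $R$, $\nabla$ and $\{\,,\}$ are natural under pullback by smooth maps of the base.

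A *horizontal 1-form* is a sum $\lambda=\sum u_j\beta_j$, where $u_j\in C^\infty(E)$ and the $\beta_j$ are 1-forms on $\Sigma$. Adding $d\lambda$ does not change $\alpha$ on the fibres, and
$$R(\alpha+d\lambda)=R(\alpha)+\sum_j\big(u_j\,d\beta_j+\nabla u_j\wedge\beta_j\big)-\sum_{j<l}\{u_j,u_l\}\,\beta_j\wedge\beta_l. \tag{3}$$
Indeed, any product of three 1-forms from $\Sigma$ vanishes, so
$$(\alpha+d\lambda)^{k+1}=\alpha^{k+1}+(k+1)\alpha^k\wedge d\lambda+\tbinom{k+1}{2}\alpha^{k-1}\wedge(d\lambda)^2,$$
and $(d\lambda)^2=-2\sum_{j<l}du_j\wedge du_l\wedge\beta_j\wedge\beta_l$.

**Lemma 3.** *Let $E$ be the compact total space of a bundle with closed connected fibres, carrying a smooth family of symplectic forms. If $h\in C^\infty(E)$ has mean zero on each fibre, then $h=\sum_{i=1}^m\{u_i,v_i\}$ with $u_i,v_i\in C^\infty(E)$. Given an open cover of $E$, each pair $u_i,v_i$ can be chosen with support in one member of the cover.*

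*Proof.* Denote the fibrewise form by $\alpha$. By (P), $h\alpha^k$ has a smooth fibrewise primitive. Wedging with $\alpha^{k-1}$ is an isomorphism from 1-forms to $(2k-1)$-forms on each fibre. So the primitive equals $k\,\xi\wedge\alpha^{k-1}$ for a fibrewise 1-form $\xi$. Using a partition of unity and cut-off local coordinates, write $\xi=\sum u_i\,dv_i$ with the required supports. Fibrewise differentiation gives $h=\sum\{u_i,v_i\}$. ∎

### Shrinking the volume

Let $Q=[0,1]^2$ and $\sigma=dx\wedge dy$. A *pinch* $c:Q'\to Q$ is obtained by replacing finitely many disjoint interior discs of $Q$ by one-holed tori. The smooth map $c$ sends each torus into the disc it replaced and is the identity elsewhere. We also write $c$ for the induced maps of pulled-back bundles.

**Lemma 4.** *Let $B$ be a closed manifold and $E\to B\times Q$ a bundle with closed connected fibre $F^{2k}$. Let $E_b$ be the part over $\{b\}\times Q$. Let $\omega_b$ be a smooth family of closed 2-forms on the $E_b$, nondegenerate on the fibres, with $R(\omega_b)>0$.*

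*For every $\varepsilon>0$ there are a pinch $c:Q'\to Q$, horizontal 1-forms $\lambda_b$ on $c^*E_b$, and 2-forms $\rho_b$ on $Q'$, such that*
$$\omega'_b=c^*\omega_b+d\lambda_b+\rho_b$$
*satisfies $R(\omega_b')>0$ and $\int(\omega'_b)^{k+1}<\varepsilon$ for all $b$. The forms $\lambda_b,\rho_b$ depend smoothly on $b$ and vanish over a fixed neighbourhood of $\partial Q'$.*

*Proof.* Write $R(\omega_b)=(r+h)\sigma$, where $r$ is a function on $B\times Q$ and $h$ has mean zero on each fibre. By Lemma 3,
$$h=\sum_{i=1}^mh_i,\qquad h_i=\{u_i,v_i\}.$$

*A model square.* Fix a pinch $c_0:\hat Q\to Q$ with $m$ tori. Arrange that the $i$-th torus contains a smaller one-holed torus $H_i$ near which $c_0$ is constant.

Given $\varepsilon_1>0$, choose a smooth function $\chi:Q\to[0,1]$ that vanishes near $\partial Q$, equals $1$ on the replaced discs, and satisfies $\int(1-\chi)\sigma<\varepsilon_1$. Choose closed 1-forms $\varphi_i,\psi_i$ supported in the interior of $H_i$, with
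$$\int\varphi_i\wedge\psi_i=\int\chi\sigma.$$
The form $\varphi_i\wedge\psi_i-c_0^*(\chi\sigma)$ has integral zero. It has compact support in the connected open surface $\operatorname{int}\hat Q\setminus\bigcup_{j\ne i}H_j$. Hence there is a 1-form $\mu_i$, compactly supported in that surface, with
$$d\mu_i=\varphi_i\wedge\psi_i-c_0^*(\chi\sigma).$$

Let $Z\subset\operatorname{int}\hat Q$ be a compact set containing the inserted tori and the supports of $\chi\circ c_0$ and all the $\mu_i$. Fix a 2-form $\nu\ge0$ on $\hat Q$ that is positive on $Z$ and vanishes near the boundary.

*Many small copies.* Divide $Q$ into $N^2$ squares of side $\delta=1/N$, and replace each by a copy of $\hat Q$. This defines a pinch $c:Q'\to Q$. On each copy, $c$ is $c_0$ followed by scaling by $\delta$ and a translation. Pull back all functions by $c$, and on each copy put
$$\lambda_b=\sum_i\big(\delta u_i\varphi_i+\delta v_i\psi_i+\delta^2h_i\mu_i\big),\qquad
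\rho_b=-\delta^2r\,c_0^*(\chi\sigma)+C\delta^3\nu,$$
where $C$ will be chosen below.

We compute the terms in (3), measuring sizes on the fixed surface $\hat Q$.

- The original curvature is $\delta^2(r+h)\,c_0^*\sigma$.
- The terms $u_j\,d\beta_j$ contribute $\delta^2\sum_ih_i\,\varphi_i\wedge\psi_i-\delta^2h\,c_0^*(\chi\sigma)$.
- The brackets among the $u_i$ and $v_i$ contribute $-\delta^2\sum_ih_i\,\varphi_i\wedge\psi_i$, because the $H_i$ are disjoint.
- The terms $\nabla u_i\wedge\varphi_i$ and $\nabla v_i\wedge\psi_i$ vanish, because $c$ is constant on $H_i$.
- The terms $\delta^2\nabla h_i\wedge\mu_i$ are $O(\delta^3)$, because the derivative of $c$ is $O(\delta)$.
- Each remaining bracket involves some $h_i$ and has coefficient $\delta^3$ or $\delta^4$.

The terms containing $\varphi_i\wedge\psi_i$ cancel, and we get
$$R(\omega'_b)=\delta^2(r+h)\,c_0^*\big((1-\chi)\sigma\big)+C\delta^3\nu+\mathcal E .$$
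Here $\mathcal E$ is independent of $C$ and is supported over $Z$. By compactness of $E$, we have $|\mathcal E|\le C_0\delta^3\nu$, with $C_0$ independent of $N$, of $b$ and of the small square. Take $C=C_0+1$.

Since $r+h>0$, the first term is nonnegative everywhere and positive off $Z$. The sum of the other two terms is nonnegative everywhere and positive over $Z$. Thus $R(\omega_b')>0$. Summing over the $N^2$ squares gives
$$\int(\omega_b')^{k+1}\le(k+1)\Big(\int_F\omega_b^k\Big)\Big(\varepsilon_1\max_E(r+h)+2C\delta\int_{\hat Q}\nu\Big).$$
Choose first $\varepsilon_1$ small and then $N$ large. ∎

**Remark 5.** Over a copy of $H_i$, the pulled-back bundle is the product of $H_i$ with a single fibre, and only the $i$-th summand of $\lambda_b$ can be nonzero. So away from the supports of $u_i$ and $v_i$, the form $\omega'_b$ is there the sum of the symplectic form of that fibre and an area form on $H_i$.

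**Proposition 6.** *Let $S\to B$ be a smooth marked surface bundle over a closed connected manifold. Let $E\to S$ be a bundle with closed connected fibre $F^{2k}$. Let $\alpha$ be a closed 2-form on $E$, nondegenerate on these fibres, and suppose that*
$$V=\int_{E_b}\alpha^{k+1}>0,$$
*where $E_b$ is the fibre of $E\to B$. Then there are a marked surface bundle $S'\to B$ and a map $c:S'\to S$ over $B$, of degree one on fibres, with the following property. The class $c^*[\alpha]$ on $E'=c^*E$ has a representative that is symplectic, with the correct orientation, on every $E'_b$.*

*Proof.* Following Thurston, choose a smooth family of area forms $\sigma_b$ on the surfaces $S_b$, so large that $\omega_b=\alpha|_{E_b}+\sigma_b$ has $R(\omega_b)>0$. Integrating $\omega_b^{k+1}$ along $F$ gives area forms $\tau_b$ on $S_b$.

The marking contains a product $B\times Q$. Choose a smooth family of area forms $\tau_b'$, with the same total areas as $\tau_b$, for which $S_b\setminus Q$ has area less than $V/2$. Moser's argument and (P) give a smooth family of diffeomorphisms $\Phi_b$ with $\Phi_b^*\tau_b=\tau_b'$. Move the embedding of $B\times Q$ by these diffeomorphisms. The integral of $\omega_b^{k+1}$ over the part of $E_b$ outside $Q$ is now less than $V/2$.

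Apply Lemma 4 over $B\times Q$ with $\varepsilon=V/2$, and leave the rest unchanged. We obtain a bundle $S'$, which we mark by a disc in $Q'$, and symplectic forms on the $E'_b$ whose top powers have integral less than $V$. Add a positive multiple, depending smoothly on $b$, of a fixed nonnegative bump 2-form on $Q'$, so that the integral becomes exactly $V$.

The resulting symplectic forms can be written as
$$c^*\alpha|_{E_b'}+d\lambda_b+\rho'_b,$$
where $\rho_b'$ is a 2-form on $S'_b$. By Stokes' theorem, their top powers have integral
$$V+(k+1)\Big(\int_F\alpha^k\Big)\int_{S'_b}\rho'_b .$$
Hence $\int\rho'_b=0$. By (P), $\rho'_b=d\beta_b$ for a smooth family $\beta_b$, and the family $\lambda_b+\beta_b$ extends to a 1-form $\Lambda$ on $E'$. The form $c^*\alpha+d\Lambda$ is the required representative. ∎

## 4. Proofs of Theorems A and B

**Proof of Theorem A.** Replace $X$ by a finite connected subcomplex carrying $z$. Since $a^n\neq0$, each $a^j$ with $j\le n$ is nonzero. Choose $z_j\in H_{2j}(X)$ with $\langle a^j,z_j\rangle>0$ and $z_n=z$. Proposition 2 gives a tower and a map $f$ with
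$$f_*[F_j]=d_jz_j\qquad(1\le j\le n). \tag{4}$$

We show by induction on $k$ that they can be chosen so that (4) holds and $f^*a$ has a representative $\alpha$ with $\alpha^k>0$ on all fibres of $M\to M_{n-k}$.

For $k=1$, choose fibrewise area forms of total area $\langle a,z_1\rangle$. By (P), any representative of $f^*a$ can be changed by an exact form so that it restricts to them.

Suppose the statement holds for some $k<n$. Apply Proposition 6 to
$$E=M,\qquad S=M_{n-k},\qquad B=M_{n-k-1}.$$
Its hypothesis holds because $V=d_{k+1}\langle a^{k+1},z_{k+1}\rangle>0$. Replace $M_j$ by $c^*M_j$ for $j\ge n-k$, and replace $f$ by $f\circ c$. The result is again a tower. Each new $F_j$ maps with degree one to the old one, so (4) still holds. This proves the statement for $k+1$.

The case $k=n$ is the theorem. ∎

**Proof of Theorem B.** We use two h-principles of Gromov ([Gr2, §3.4.2]; see also [EM, Theorem 12.1.1]). Let $(M,\omega)$ be closed symplectic, and let $f:M\to Y$ satisfy $f^*[\omega_Y]=[\omega]$. Suppose that $f$ is covered by a bundle map $A:TM\to TY$ with $A^*\omega_Y=\omega$.

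1. If $\dim M<\dim Y$, then $f$ is homotopic to a symplectic immersion.
2. If $\dim M\le\dim Y-4$, the map $f$ is an embedding, and $df$ is homotopic to $A$ through injective bundle maps covering $f$, then $f$ is isotopic to a symplectic embedding.

Write $\dim Y=2N$, and take $(M,\omega,f)$ from Theorem A with $X=Y$ and $a=[\omega_Y]$. The space of linear symplectic embeddings $\mathbb R^{2n}\to\mathbb R^{2N}$ is homotopy equivalent to $U(N)/U(N-n)$, which is $2(N-n)$-connected. So $A$ exists when $N\ge2n$, and statement 1 gives an immersion.

If $N>2n$, we may assume by general position that $f$ is an embedding. The space of injective linear maps $\mathbb R^{2n}\to\mathbb R^{2N}$ is $(2N-2n-1)$-connected, hence $2n$-connected. So $df$ is homotopic to $A$ through injective bundle maps. The codimension is at least $2n+2\ge4$, and statement 2 applies. ∎

## 5. Prescribing the fundamental group

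**Proof of Theorem C.** Put $\Gamma=\pi_1X$. Take a finite connected subcomplex carrying $z$ and generators of $\Gamma$, and attach finitely many 2-cells to kill the kernel on $\pi_1$. The result maps to $X$, so we may assume that $X$ is finite.

Proposition 2 gives a surface bundle $p:M\to\Sigma$ with fibre $F$ and a map $f:M\to X$ such that
$$f_*[M]=z,\qquad\langle f^*a,[F]\rangle>0,\qquad f(\Sigma\times D)=x_0,$$
and $\pi_1F\to\Gamma$ is onto. We modify these data in five steps, keeping the same names.

*Step 1: enlarging the fibre.* The kernel of $\pi_1F\to\Gamma$ is normally generated by finitely many closed curves in general position. After an isotopy, every curve meets $\operatorname{int}D$ and all double points lie there.

Add the following pieces inside $D$, simultaneously in all fibres, and map them to $x_0$:

- a handle at each double point, with one strand rerouted over it;
- one further handle on each curve, which that curve runs over once;
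- three disjoint surfaces $P_0,P_1,P_2$ of genus three with connected boundary, away from the curves and the other handles.

This does not change $f_*[M]$ or $f_*[F]$. Let $\mathcal C$ consist of the rerouted curves and the standard generating curves of all the added pieces. These curves are simple and nonseparating, and they normally generate the kernel of $\pi_1F\to\Gamma$.

For $\ell\in\mathcal C$, define a subsurface $W_\ell\supset\ell$ as follows. If $\ell\subset P_j$, put $W_\ell=P_j$. Otherwise take a regular neighbourhood of the union of $\ell$, $P_0$ and an arc joining them, disjoint from $P_1\cup P_2$. In both cases $W_\ell$ is connected of genus three. The map $f|W_\ell$ is null-homotopic, since $W_\ell$ retracts to a graph whose fundamental group maps trivially.

*Step 2: adding vanishing cycles.* The mapping class group of $W_\ell$ relative to its boundary is perfect, because the genus is at least three [Ko, §5]. So the Dehn twist about $\ell$ is a product of commutators supported in $W_\ell$. This gives a Lefschetz fibration $L_\ell$ over a closed surface, with fibre $F$ and a single vanishing cycle $\ell$, which is a product outside $W_\ell$.

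The map $f|F$ factors through $F/W_\ell$, up to a homotopy fixed on $P_1\cup P_2$. We obtain a map $L_\ell\to F/W_\ell\to X$. It represents zero in $H_4(X)$, since it factors through a 2-complex. Take the fibre sum of $M$ with all the $L_\ell$, gluing the maps by these homotopies.

The resulting Lefschetz fibration $p:M\to\Sigma$ still has $f_*[M]=z$. It also has the following properties.

**(a)** There is a tree $T\subset\Sigma$ joining a regular value to all critical values, along which the vanishing cycles are the curves of $\mathcal C$.

**(b)** There are disjoint subfibrations $\mathcal P_1,\mathcal P_2\subset M$, with regular fibres $P_1,P_2$, on which $f$ equals $x_0$.

**(c)** Let $g$ be the genus of $\Sigma$. There are disjoint one-holed tori $H_1,\dots,H_g\subset\Sigma\setminus T$ and indices $j(i)\in\{1,2\}$ such that $\mathcal P_{j(i)}$ is a product over $H_i$.

For (c), choose each $H_i$ inside one connected summand of $\Sigma$. Over each summand, at least one of $\mathcal P_1,\mathcal P_2$ is a product.

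*Step 3: a symplectic form.* All fibres are irreducible and $f^*a$ is positive on them. Gompf's construction [GS, Theorem 10.2.18 and its proof] gives a closed form $\eta$ representing $f^*a$, positive on the fibres away from the critical points, such that $\eta+K\sigma_\Sigma$ is symplectic for all large $K$. Here $\sigma_\Sigma$ is an area form on $\Sigma$.

We modify $\eta$ over slightly larger one-holed tori $H_i^+\supset H_i$. Fix an area form $\omega_F$ on $F$ of total area $\langle f^*a,[F]\rangle$. Choose a representative $\alpha_0$ of $f^*a$ equal to $\omega_F$ on each $H_i^+\times P_{j(i)}$. This is possible because both classes vanish there. Write $\eta-\alpha_0=d\lambda_0$.

Cover $\Sigma$ by $U_0=\Sigma\setminus\bigcup H_i$ and finitely many discs $U_l$, $l\geq1$, each inside some $H_i^+$. Over such a disc, trivialize $M$ compatibly with the product $H_i^+\times P_{j(i)}$, and write $\omega_F-\alpha_0=d\lambda_l$. The form $\lambda_l$ is closed on $U_l\times P_{j(i)}$. Since $H^1(F;\mathbb R)\to H^1(P_{j(i)};\mathbb R)$ is onto, we can subtract a closed form to make $\lambda_l$ vanish there.

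For a subordinate partition of unity $\chi_l$, put
$$\alpha=\alpha_0+\sum_{l\ge0}d(\chi_l\lambda_l).$$
This form is positive on the fibres, equals $\eta$ near the singular fibres, and equals $\omega_F$ on each $H_i\times P_{j(i)}$. For large $K$, the form $\omega=\alpha+K\sigma_\Sigma$ is therefore symplectic and satisfies:

**(d)** On each $H_i\times P_{j(i)}$, the form $\omega$ is a sum of area forms from the two factors.

*Step 4: correcting the class.* In each $H_i$ choose simple closed curves $\gamma_i,\gamma_i'$ meeting transversely once. Extend $T\cup\bigcup(\gamma_i\cup\gamma_i')$ to a graph whose complement is an open disc. Put $V=\langle a^2,z\rangle$. In this disc choose a square $Q$ so large that the integral of $\omega^2$ outside $p^{-1}(Q)$ is less than $V/2$. Shrink each $H_i$ towards $\gamma_i\cup\gamma_i'$ so that it misses $Q$.

Apply Lemma 4 over $Q$, with $B$ a point and $\varepsilon=V/2$. By Lemma 3, we may take each pair $u_i,v_i$ to be supported away from $\mathcal P_1$ or away from $\mathcal P_2$. Then add a nonnegative form from the base so that $\int\omega^2=V$. The computation at the end of Proposition 6 shows that now $[\omega]=f^*a$.

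Add the new one-holed tori from Lemma 4 to the list $H_i$, and choose curves $\gamma_i,\gamma_i'$ in them too. By Remark 5, properties (a)–(d) hold for the new fibration.

*Step 5: killing the loops of the base.* In each of $P_1,P_2$, choose two disjoint pairs of simple closed curves $(s,s^*)$ and $(t,t^*)$, each pair meeting transversely once. By (d), the $2g$ tori
$$\gamma_i\times s,\quad\gamma_i'\times t\ \subset\ H_i\times P_{j(i)}$$
are disjoint and Lagrangian. Let $M^\circ$ be the complement of small tubular neighbourhoods of them.

We claim that their meridians are trivial in $\pi_1M^\circ$. The surface $\Sigma^\circ=\Sigma\setminus\bigcup(\gamma_i\cup\gamma_i')$ is connected and contains $T$, and its preimage misses the tori. A loop in a regular fibre of $\mathcal P_j$ over $\Sigma^\circ$ can be transported within $\mathcal P_j$ to the root of $T$. There it lies in the normal closure of the vanishing cycles. So it is null-homotopic in the complement of the tori.

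The torus $\gamma_i'\times s^*$ meets $\gamma_i\times s$ transversely in one point and misses the other $2g-1$ tori. Hence the meridian of $\gamma_i\times s$ is a commutator, one of whose entries is freely homotopic to $\{b\}\times s^*$ with $b\in\gamma_i'\setminus\gamma_i$. Moving $b$ slightly into $\Sigma^\circ$ shows that this entry is trivial. The torus $\gamma_i\times t^*$ gives the same conclusion for $\gamma_i'\times t$. This proves the claim, so $\pi_1M^\circ=\pi_1M$.

Perform Luttinger surgery [ADK, §2] on these tori along $\gamma_i$ and $\gamma_i'$ respectively. This reglues each tubular neighbourhood so that the new meridian is a push-off of the chosen curve times the old meridian or its inverse. The result is a symplectic manifold $(M',\omega')$ with $\omega'=\omega$ on $M^\circ$. By (b), $f|M^\circ$ extends by the constant $x_0$ to a map $f':M'\to X$, and $f'_*[M']=z$.

By the claim, $\pi_1M'$ is the quotient of $\pi_1M$ by the normal closure of lifts of all the $\gamma_i,\gamma_i'$. These curves normally generate $\pi_1\Sigma$. The exact sequence $\pi_1F\to\pi_1M\to\pi_1\Sigma\to1$ therefore shows that $\pi_1F\to\pi_1M'$ is onto. Its kernel contains $\mathcal C$. The composite $\pi_1F\to\pi_1M'\to\Gamma$ is onto, with kernel normally generated by $\mathcal C$. Hence $f'$ is an isomorphism on $\pi_1$.

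Finally, the connecting map
$$H^1(M^\circ;\mathbb R)\to H^2(M',M^\circ;\mathbb R)\cong\mathbb R^{2g}$$
is evaluation on the new meridians. It is onto, because they project to a basis of $H_1(\Sigma)$. So $H^2(M';\mathbb R)\to H^2(M^\circ;\mathbb R)$ is injective. The classes $[\omega']$ and $f'^*a$ agree on $M^\circ$, so they are equal. ∎

**Proof of Corollary D.** For part 1, let $W$ be the given manifold. Apply Theorem A to $X=W\vee\mathbb{CP}^n$, with $z=[W]+[\mathbb{CP}^n]$ and $a$ the hyperplane class. Then collapse $\mathbb{CP}^n$.

For part 2, a symplectic form on $M$ is aspherical exactly when its class is pulled back from $K(\pi_1M,1)$; see [IKRT] or [KRT2, §2]. In dimension at least four this forces $a^2\ne0$ for some $a$. Conversely, if $a^2\neq0$, choose $z\in H_4(\Gamma)$ with $\langle a^2,z\rangle>0$ and apply Theorem C to $X=K(\Gamma,1)$. ∎

## 6. Two necessary restrictions

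**A multiple is needed in Theorem A for every $n\ge3$.** On a closed almost complex manifold, mod 2 characteristic classes of odd degree vanish. By Wu's formula, so does every Steenrod operation of odd degree into the top dimension. This applies to the Milnor derivation $Q_1$, which has degree three.

In the mod 2 cohomology of $X_0=(\mathbb{RP}^\infty)^3$, the class
$$y=Q_1(x_1x_2x_3)=x_1^4x_2x_3+x_1x_2^4x_3+x_1x_2x_3^4$$
has $Sq^1y\ne0$. A mod 2 class that vanishes on all integral cycles is the reduction of an integral class, and so is killed by $Sq^1$. Hence $y$ is nonzero on some $z_0\in H_6(X_0)$.

Take $X=(X_0\times\mathbb{CP}^{n-3})\vee\mathbb{CP}^n$, with $a$ the hyperplane class of $\mathbb{CP}^n$. The class $z=z_0\times[\mathbb{CP}^{n-3}]+[\mathbb{CP}^n]$ has $\langle a^n,z\rangle=1$ and pairs nontrivially with the image of $Q_1$. So no symplectic manifold represents it.

**Lê's conjecture fails in codimension two in every dimension $2N\ge4$.** Let $Y=S^2\times T^{2N-2}$, with the standard integral product form $\omega_S+\omega_T$. The Poincaré dual of $b=2[\omega_T]-[\omega_S]$ has positive symplectic volume.

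Suppose a symplectic submanifold represents a positive multiple of this class. It is $J$-holomorphic for some compatible $J$. By [Gr1], a $J$-holomorphic sphere in the class $[S^2\times\mathrm{pt}]$ passes through any given point outside the submanifold. Positivity of intersections then contradicts $\langle b,[S^2\times\mathrm{pt}]\rangle=-1$.
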